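\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
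\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ldim}{ldim}

\title[Closedness and the $p$-adic logarithm]{Exponential-algebraic closedness, the $p$-adic logarithm and quasiminimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $p$-adic versions of Zilber's exponential-algebraic closedness and quasiminimality conjectures, with Iwasawa's logarithm $\log:\CC_p^\times\to\CC_p$ in the role of complex exponentiation.
We show that every free and rotund variety, of any dimension, meets the graph of $\log$ in a Zariski dense set, and that the solutions can be chosen linearly independent over any given finite set.
No blurring and no unproved hypothesis is needed.
We deduce that $(\CC_p,+,\cdot,\log)$ is quasiminimal and is isomorphic to $(\Qpbar,+,\cdot,\log)$.
Finally, we show that it is isomorphic to the corresponding pseudo-exponential field if and only if the $p$-adic Schanuel conjecture holds.
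\end{abstract}

\maketitle

\section{Introduction}

Zilber \cite{Zil05} proposed a complete description of the systems of exponential polynomial equations that can be solved in $\CC$.
Schanuel's conjecture restricts the solutions of overdetermined systems, and the \emph{exponential-algebraic closedness} conjecture predicts that there is no further obstruction: every free and rotund subvariety of $\GG_a^n\times\GG_m^n$ should meet the graph of $\exp$.
Zilber also conjectured that $(\CC,+,\cdot,\exp)$ is quasiminimal and, more strongly, that it is isomorphic to a \emph{pseudo-exponential field} which he characterized by a list of axioms.
Bays and Kirby \cite{BK18} showed that closedness implies quasiminimality.

These conjectures are open.
Closedness is known, for example, when the projection of the variety to $\GG_a^n$ is dominant \cite{BM17,AKM23} or is a curve \cite{MM24}, and for the product of a linear space with a subvariety of the torus \cite{Gal23}; see \cite{Asl24} for a survey.
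Quasiminimality is known for complex powers \cite{GK24} and for blurrings of $\exp$ by countable dense groups \cite{Kir19}.

Eterovi\'c and Vermeulen \cite{EV26} recently took up these questions over $\CC_p$.
The $p$-adic exponential converges only on a small disc, so they replaced it by the Tate uniformization of an elliptic curve, for which they proved closedness after blurring by a dense set.
In this article we return to exponentiation itself, through its inverse.
Fix an algebraic number $\varpi\in\CC_p$ with $0<|\varpi|<1$, the classical choice being $\varpi=p$.
The logarithm extends uniquely to a homomorphism $\log:\CC_p^\times\to\CC_p$ with $\log\varpi=0$.
We put
\[
G=\GG_a\times\GG_m,\qquad \Gamma=\{(\log w,w): w\in\CC_p^\times\}\subset G(\CC_p).
\]
Near the identity, $\Gamma$ is the graph of the $p$-adic exponential.
The model theory of this logarithm on $\QQ_p$ was studied by Mariaule \cite{Mar18}.

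Our main result is that closedness holds for $\Gamma$ in every dimension.
Freeness and rotundity are recalled in \S\ref{sec:rotund}.

\begin{thm}[Exponential-algebraic closedness]\label{thm:eac}
Let $V\subseteq G^n$ be an irreducible variety over $\CC_p$ which is rotund and multiplicatively free.
\begin{enumerate}
\item The set $V\cap\Gamma^n$ is Zariski dense in $V$.
\item Suppose that $V$ is free, and let $A\subset\CC_p$ be finite. Then the points $(z,w)\in V\cap\Gamma^n$ for which $z_1,\ldots,z_n$ are $\QQ$-linearly independent modulo the $\QQ$-span of $A$ are Zariski dense in $V$.
\end{enumerate}
\end{thm}

The group $\Gamma$ is closed and the kernel of $\log$ is discrete, so the density arguments of \cite{Kir19,EV26} do not apply here.
Part (2) gives the \emph{strong} closedness axiom in the form used in \cite{BK18}.
Over $\CC$, Kirby and Zilber \cite{KZ14} derive strong closedness from closedness using both Schanuel's conjecture and the Zilber--Pink conjecture for tori; see \cite{Man16,Bay26} for work on removing the latter.

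We next obtain the analog of the quasiminimality conjecture.

\begin{thm}[Quasiminimality]\label{thm:qm}
The structure $(\CC_p,+,\cdot,\log)$ is quasiminimal, and it is isomorphic to $(\Qpbar,+,\cdot,\log)$.
\end{thm}

In particular, neither $\QQ_p$ nor the valuation ring is definable from the logarithm, and $\CC_p$ has discontinuous automorphisms which commute with $\log$.

The construction of \cite{BK18} produces a pseudo-exponential field $\BB_\varpi$ with the same kernel as $\log$ (see \S\ref{sec:schanuel}).
Our results verify all of its axioms for $\CC_p$ except the Schanuel property.

\begin{thm}\label{thm:iso}
The $p$-adic Schanuel conjecture holds if and only if $(\CC_p,+,\cdot,\Gamma)$ is isomorphic to $\BB_\varpi$.
\end{thm}

The proof of Theorem~\ref{thm:eac} has two parts.
The first is algebraic.
We parametrize a Zariski dense piece of $V$ by convergent Laurent series in variables $t_1,\ldots,t_m$, in such a way that the equations $z_j=\log w_j$ reduce to a system
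\[
\log t_i=\ell_i(t_1,\ldots,t_m),\qquad i=1,\ldots,m.
\]
Since the equations defining $V$ may involve iterated logarithms, the main difficulty is to find an order in which to solve them.
We obtain it from a filtration of $\QQ^n$ which minimizes a sum of transcendence degrees.
The second part is analytic.
On a polydisc $|t_i/c_i-1|<1$ the functions $\ell_i$ are bounded and the logarithm is not, and this forces a solution.

The use of valuations on subvarieties of tori is related to Gallinaro's tropical method \cite{Gal23}, and the minimization is modelled on weight splitting in matroid intersection \cite{Fra81} and on combinatorial relaxation \cite{Mur95}.
The analytic part has no counterpart over $\CC$, where $|t|$ determines the real part of $\log t$, and we make no claim about the complex conjectures.

\subsection{Structure of the paper}

\begin{enumerate}
\item[\S\ref{sec:prelims}:] We collect facts about the logarithm, rotundity and logarithmic forms, and we introduce the fields of series that we use.
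\item[\S\ref{sec:formal}:] We construct the parametrization described above.
\item[\S\ref{sec:closedness}:] We specialize it to points of $\CC_p$ and prove Theorem~\ref{thm:eac}.
\item[\S\ref{sec:model}:] We verify the countable closure property and prove Theorems~\ref{thm:qm} and~\ref{thm:iso}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelims}

All fields have characteristic zero, and subvarieties are closed and irreducible.
We write $\td(S/k)$ for the transcendence degree of $k(S)$ over $k$.
We order $\QQ^m$ by declaring a vector positive if its last non-zero coordinate is positive.
Thus $\QQ^m=\QQ^m\times\{0\}$ is a convex subgroup of $\QQ^{m+d}$, with quotient $\QQ^d$.

\subsection{The \texorpdfstring{$p$}{p}-adic logarithm}

Write $K=\CC_p$.
Let $v:K^\times\to\QQ$ be the valuation with $v(p)=1$, let $\cO$ be its valuation ring and $\cM$ its maximal ideal, and let $\DD_p=\{x: v(x)>1/(p-1)\}$.
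We refer to \cite[Ch.~5]{Rob00} for the following facts.

The series $\log(1+x)=\sum_{j\geq1}(-1)^{j-1}x^j/j$ converges on $\cM$, and it inverts $\exp:\DD_p\to1+\DD_p$.
Every element of $K^\times$ has a positive power in $\varpi^\ZZ(1+\DD_p)$, so $\log$ extends uniquely to a homomorphism on $K^\times$ with $\log\varpi=0$.
This extension is surjective and locally analytic, with derivative $1/w$.
Its kernel, which we denote by $\varpi^\QQ$, consists of all roots of all integer powers of $\varpi$.
In particular the kernel contains the roots of unity and is contained in $\overline{\QQ}$.

\subsection{Free and rotund varieties}\label{sec:rotund}

We use coordinates $z=(z_1,\ldots,z_n)$ on $\GG_a^n$ and $w=(w_1,\ldots,w_n)$ on $\GG_m^n$.
For $\mu\in\QQ^n$ put $z_\mu=\sum_j\mu_jz_j$, and for $\mu\in\ZZ^n$ put $w^\mu=\prod_jw_j^{\mu_j}$.
For a subspace $N\subseteq\QQ^n$, let $z_N$ and $w^N$ be the sets of all $z_\mu$ and all $w^\mu$ with $\mu\in N\cap\ZZ^n$.

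\begin{defn}
Let $V\subseteq G^n$ be a subvariety over an algebraically closed field $k$, and view the coordinates as elements of $k(V)$.
We call $V$
\begin{enumerate}
\item \emph{rotund} if $\td(z_N,w^N/k)\geq\dim N$ for every subspace $N\subseteq\QQ^n$,
\item \emph{multiplicatively free} if $w^\mu\notin k$ for every non-zero $\mu\in\ZZ^n$, and
\item \emph{free} if $w^\mu\notin k$ and $z_\mu\notin k$ for every non-zero $\mu\in\ZZ^n$.
\end{enumerate}
\end{defn}

Taking $N$ to be the row space of an integer matrix recovers the usual definition of rotundity.
These conditions are invariant under the action of $\mathrm{GL}_n(\ZZ)$ on $G^n$.

\begin{thm}[Ax {\cite[Theorem 3]{Ax71}}]\label{thm:ax}
Let $\Delta$ be a set of derivations on a field $F$, with common kernel $C$.
Let $x_1,\ldots,x_l\in F$ be $\QQ$-linearly independent modulo $C$, and let $y_1,\ldots,y_l\in F^\times$ satisfy $\partial y_j=y_j\partial x_j$ for all $j$ and all $\partial\in\Delta$.
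Then $\td(x,y/C)\geq l+\rk(\partial x_j)_{\partial,j}$.
\end{thm}

Put $\eta_j=dz_j-dw_j/w_j$.
The following consequence of Ax's theorem is well known (compare \cite{Kir09}).

\begin{lem}\label{lem:forms}
A subvariety $V\subseteq G^n$ over $k$ is rotund if and only if $\eta_1,\ldots,\eta_n$ are linearly independent over $k(V)$ in $\Omega_{k(V)/k}$.
\end{lem}

\begin{proof}
If the forms are independent, then the forms $\sum_j\mu_j\eta_j$ with $\mu\in N$ span a space of dimension $\dim N$.
They come from the subfield $k(z_N,w^N)$, so $V$ is rotund.

Conversely, suppose that $V$ is rotund and that the forms span a space of dimension $\rho$.
Let $\Delta$ be the space of $k$-derivations of $k(V)$ which annihilate them, so $\dim\Delta=\dim V-\rho$.
Let $C$ be its common kernel and let $N=\{\mu: z_\mu\in C\}$.
Then $w^N\subseteq C$, so $\td(C/k)\geq\dim N$.
Choose $n-\dim N$ of the $z_j$ which form a basis of the $\QQ$-span of $z$ modulo $C$.
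An element of $\Delta$ which kills these kills $z$ and $w$, and so is zero.
Hence Theorem~\ref{thm:ax} gives
\[
\td(k(V)/C)\geq n-\dim N+\dim V-\rho.
\]
Adding the two inequalities gives $\rho\geq n$.
\end{proof}

\subsection{Logarithmic forms}

Let $k\subseteq k'$ be algebraically closed fields, and let $R/k$ be a finitely generated extension of transcendence degree $d$.
Given a valuation $u:R^\times\to\ZZ^d$, we define $k'$-linear maps from $k'\otimes_\ZZ\bigwedge^dR^\times$ to $k'\otimes_k\Omega^d_{R/k}$ and to $k'$ by
\begin{align*}
\dlog(f_1\wedge\cdots\wedge f_d)&=\frac{df_1}{f_1}\wedge\cdots\wedge\frac{df_d}{f_d},\\
{\det}_u(f_1\wedge\cdots\wedge f_d)&=\det(u(f_1),\ldots,u(f_d)).
\end{align*}
The next lemma says that a non-zero form of this kind has a non-zero iterated residue.
Such statements are familiar in Hodge theory (compare \cite{BD25}), and we include a direct proof.

\begin{lem}\label{lem:residue}
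If $\dlog\alpha\neq0$, then there is a valuation $u:R^\times\to\ZZ^d$, trivial on $k$, with ${\det}_u\,\alpha\neq0$.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
Let $d\geq1$.
Choose a smooth projective model $X$ of $R$ over $k$ on which the zeros and poles of the functions occurring in $\alpha$ form a divisor with simple normal crossings.

We claim that $\omega=\dlog\alpha$ has a pole on $X_{k'}$.
The data descend to a finitely generated field, so for this we may assume that $k'=\CC$.
Suppose that $\omega$ is holomorphic, and let $\theta=\dlog(f_1\wedge\cdots\wedge f_d)$ be a non-zero term occurring in $\omega$.
The map $f=(f_1,\ldots,f_d)$ restricts to a finite \'etale map from a dense open subset of $X$ to a dense open subset of $(\mathbb{P}^1)^d$.
The trace $f_*\omega$ is holomorphic and square integrable, so it extends to a holomorphic $d$-form on $(\mathbb{P}^1)^d$, and hence is zero.
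Since $\theta$ has only simple poles, $\omega\wedge\overline{\theta}$ is integrable, and
\[
\int_X\omega\wedge\overline{\theta}=\int_{(\mathbb{P}^1)^d}f_*\omega\wedge\overline{\dlog(x_1\wedge\cdots\wedge x_d)}=0.
\]
Summing over the terms gives $\int_X\omega\wedge\overline{\omega}=0$.
So $\omega=0$, a contradiction.

Let $D$ be a prime divisor along which $\omega$ has a pole.
It is defined over $k$.
Choose a uniformizer $\pi\in R$ at $D$, and write $\alpha=\beta\wedge\pi+\gamma$, where $\beta$ and $\gamma$ involve only units at $D$.
The form $\dlog\gamma$ is regular at $D$, so the residue $\dlog(\beta|_D)$ is non-zero.
By induction there is a valuation $u':k(D)^\times\to\ZZ^{d-1}$, trivial on $k$, with ${\det}_{u'}(\beta|_D)\neq0$.
For a unit $g$ at $D$ put $u(g\pi^e)=(u'(g|_D),e)$.
This is a valuation on $R$, and ${\det}_u\,\alpha={\det}_{u'}(\beta|_D)$.
\end{proof}

\subsection{Convergent series}

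Consider the Hahn field of series $\sum c_\gamma s^\gamma$ with coefficients in $K$ and well-ordered support in $\QQ^m$, where $s=(s_1,\ldots,s_m)$.
We denote its valuation by $\ord$; it is trivial on $K$.

\begin{defn}
A \emph{system of parameters} is a tuple $t=(s^{\gamma_1},\ldots,s^{\gamma_m})$, where $\gamma_1,\ldots,\gamma_m$ is a basis of $\QQ^m$ consisting of positive elements.
Let $K\{t\}$ be the ring of power series in $t$ which converge $p$-adically on some neighbourhood of $0$.
Inside the Hahn field we put
\[
F_m=\bigcup_t K\{t\}[t_1^{-1},\ldots,t_m^{-1}],
\]
where $t$ runs over all systems of parameters.
\end{defn}

Note that $K=F_0\subset F_1\subset F_2\subset\cdots$.

\begin{lem}\label{lem:series}
The set $F_m$ is an algebraically closed field.
Given finitely many non-zero elements of $F_m$, there is a system of parameters $t$ such that each of them has the form $t^bf$, with $b\in\ZZ^m$ and $f\in K\{t\}^\times$.
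\end{lem}

\begin{proof}
We first show by induction on $m$ that a finite set $S$ of non-negative elements of $\QQ^m$ lies in the monoid generated by some positive basis.
Write its elements as $\sigma=(\sigma',a/N)$ with $a\in\NN$ and a common denominator $N$.
Take $\gamma_m=(-\delta,1/N)$, where $\delta\in\QQ^{m-1}$ is so large that every $\sigma-a\gamma_m=(\sigma'+a\delta,0)$ is non-negative.
Then apply the induction hypothesis to these differences.
It follows that the rings $K\{t\}$ form a directed system of local rings, with local inclusions.

Let $f\in K\{t\}$ be non-zero.
By Dickson's lemma, $f=\sum_{i=1}^lt^{b_i}f_i$ with distinct $b_i\in\NN^m$ and $f_i\in K\{t\}^\times$.
Suppose that $t^{b_1}$ has the least order.
Choose $t'$ such that all $t_j$ and all $t^{b_i-b_1}$ are monomials in $t'$ with exponents in $\NN$.
Then $f/t^{b_1}\in K\{t'\}^\times$.
This proves the second statement, and shows that $F_m$ is a field with valuation ring $\bigcup_tK\{t\}$.

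Each $K\{t\}$ is Henselian by the implicit function theorem, so $F_m$ is Henselian.
Its value group is divisible and its residue field $K$ is algebraically closed of characteristic zero.
Hence $F_m$ is algebraically closed.
\end{proof}

An element $f\in F_m$ of order zero is a unit in some $K\{t\}$, and we define
\[
\Log f=\log f(0)+\sum_{j\geq1}\frac{(-1)^{j-1}}{j}\left(\frac{f}{f(0)}-1\right)^j\in K\{t\}.
\]
This does not depend on $t$, and it takes products to sums.
For all $\tau\in K^m$ close to $0$ we have $(\Log f)(\tau)=\log(f(\tau))$.

\begin{lem}\label{lem:axseries}
Let $f_1,\ldots,f_l\in F_m$ have order zero and be multiplicatively independent modulo $K^\times$.
Then $\td(s,f,\Log f/K)\geq m+l$.
\end{lem}

\begin{proof}
The derivations $D_i=s_i\,\partial/\partial s_i$ preserve $F_m$, their common kernel is $K$, and $D_i\Log f_j=D_if_j/f_j$.
In particular the $\Log f_j$ are $\QQ$-linearly independent modulo $K$.
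Let $\rho=\rk(D_i\Log f_j)$.
By Theorem~\ref{thm:ax} we have $\td(f,\Log f/K)\geq l+\rho$.
The $F_m$-linear combinations of the $D_i$ which vanish on $K(f,\Log f)$ form a space of dimension $m-\rho$, and each of them is determined by its values on $s$.
Hence $\td(s/K(f,\Log f))\geq m-\rho$.
\end{proof}

\section{Existence of Formal Solutions}\label{sec:formal}

In this section we find a generic point of $V$ in some $F_m$ which satisfies each equation $z_\mu=\Log w^\mu$ whose right-hand side is defined.

\begin{thm}\label{thm:formal}
Let $V\subseteq G^n$ be a rotund and multiplicatively free variety over $K$ of dimension $n$.
Then there are $m\in\NN$ and a $K$-embedding $\iota:K(V)\to F_m$ such that, for every $\mu\in\ZZ^n$,
\[
\ord\iota(w^\mu)=0\quad\Longrightarrow\quad\iota(z_\mu)=\Log\iota(w^\mu).
\]
\end{thm}

\begin{remark}
The equation $\log\log x=(\log\log(1-x))^2$ corresponds to the variety
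\[
w_2=1-w_1,\qquad w_3=z_1,\qquad w_4=z_2,\qquad z_3=z_4^2.
\]
Here one can take $w_1=s_1$, $z_1=s_2$ and $z_2=\Log(1-s_1)$.
Then $w_4/w_1$ has order zero, which forces $z_4=s_2+g(s_1)$ with $g=\Log(s_1^{-1}\Log(1-s_1))$.
What remains to be solved is the system $\log s_1=s_2$, $\log s_2=(s_2+g(s_1))^2$.
\end{remark}

\subsection{Replacing a factor by a torus}

\begin{prop}\label{prop:torus}
Let $k\subseteq k'$ be algebraically closed fields.
Let $Y\subseteq\GG_m^a$ be a subvariety over $k$ of dimension $d$, and let $X\subseteq\GG_a^a\times G^b$ be a subvariety over $k'$.
Suppose that $Y\times X\subseteq G^{a+b}$ is rotund of dimension $a+b$.
Then there is a valuation $u:k(Y)^\times\to\ZZ^d$, trivial on $k$, such that
\begin{enumerate}
\item the map $\QQ^a\to\QQ^d$, $\mu\mapsto\sum_j\mu_ju(w_j)$, is surjective, and
\item if $U$ is its kernel and $T\subseteq\GG_m^a$ is the subtorus on which $w^\mu=1$ for all $\mu\in U\cap\ZZ^a$, then $T\times X$ is rotund.
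\end{enumerate}
\end{prop}

\begin{proof}
For $I\subseteq\{1,\ldots,a\}$ put $w_I=\bigwedge_{j\in I}w_j$.
Since $\dim X=a+b-d$, on the product of $X$ with any $d$-dimensional subvariety of $\GG_m^a$ we have
\begin{equation}\label{eq:expand}
\eta_1\wedge\cdots\wedge\eta_{a+b}=\sum_{|I|=d}\dlog w_I\wedge\xi_I,
\end{equation}
where the $\xi_I$ are forms of top degree on $X$ which do not depend on the other factor.
By Lemma~\ref{lem:forms}, this form is non-zero on $Y\times X$.
Choose a smooth point $x\in X(k')$ such that it is non-zero at some smooth point of $Y\times\{x\}$.
After choosing a basis of the top exterior power of the cotangent space at $x$, we view the $\xi_I(x)$ as scalars $c_I\in k'$.
Then $\alpha=\sum_Ic_I\otimes w_I$ satisfies $\dlog\alpha\neq0$ on $Y$.

Lemma~\ref{lem:residue} gives $u$ with ${\det}_u\,\alpha\neq0$.
Some $d\times d$ minor of the matrix $(u(w_j))_j$ is therefore non-zero, which proves (1).
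The torus $T$ is the image of the map $\GG_m^d\to\GG_m^a$, $y\mapsto(y^{u(w_j)})_j$.
The pullback of $\sum_Ic_I\dlog w_I$ along this map is
\[
({\det}_u\,\alpha)\cdot\dlog(y_1\wedge\cdots\wedge y_d)\neq0.
\]
So \eqref{eq:expand} is non-zero on $T\times X$, and (2) follows from Lemma~\ref{lem:forms}.
\end{proof}

\subsection{An optimal filtration}

For the rest of this section, $V$ is as in Theorem~\ref{thm:formal} and $L$ is an algebraic closure of $K(V)$.
By a \emph{filtration} we mean an increasing sequence $M=(M_j)_{j\in\ZZ}$ of subspaces of $\QQ^n$ with $M_j=0$ for $j\ll0$ and $M_j=\QQ^n$ for $j\gg0$.
Put
\[
\Psi(M)=\sum_{j\in\ZZ}\Big(\td\big(z_{M_{j-1}},w^{M_j}/K\big)-\dim M_{j-1}\Big).
\]
Each term is non-negative because $V$ is rotund, and almost all terms vanish because $\dim V=n$.
So $\Psi(M)\in\NN$, and we fix a filtration $M$ for which it is minimal.

After shifting the indices, we have $M_0=0$ and $M_h=\QQ^n$ for some $h$.
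After a change of coordinates in $\mathrm{GL}_n(\ZZ)$, we have $M_j=B_1\oplus\cdots\oplus B_j$, where each $B_j$ is spanned by a (possibly empty) block of standard basis vectors.
We put $B_j=0$ for $j\notin\{1,\ldots,h\}$, and write $z^{(j)},w^{(j)}$ for the coordinates in the $j$-th block.
Let $L_j$ be the algebraic closure of $K(z_{M_{j-1}},w^{M_j})$ in $L$.
Then
\[
K=L_0\subseteq L_1\subseteq\cdots\subseteq L_{h+1}=L,
\]
and $L_j$ is algebraic over $L_{j-1}(z^{(j-1)},w^{(j)})$.

\begin{defn}
Let $1\leq r\leq h+1$.
An algebraically closed field $E$ with $L_{r-1}\subseteq E\subseteq L_r$ is \emph{admissible at level $r$} if $\td(E/K)=\dim M_{r-1}$ and, for every choice of subspaces $N_j\subseteq B_j$,
\begin{equation}\label{eq:admissible}
\td(w^{N_r}/E)+\sum_{j=r+1}^{h+1}\td\big(z_{N_{j-1}},w^{N_j}/L_{j-1}\big)\ \geq\ \sum_{j=r}^{h}\dim N_j.
\end{equation}
\end{defn}

When $N_j=B_j$ for all $j$, the inequality reads $\td(w^{(r)}/E)+\td(L/L_r)\geq\td(L/E)$.
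So for admissible $E$ it is an equality in this case, and $L_r$ is algebraic over $E(w^{(r)})$.
In particular, only $L$ is admissible at level $h+1$.

\begin{lem}\label{lem:start}
The field $K$ is admissible at level $1$.
\end{lem}

\begin{proof}
Given subspaces $N_j\subseteq B_j$, the spaces $M'_j=M_{j-1}\oplus N_j$ form a filtration.
The $j$-th term of $\Psi(M')$ exceeds the $(j-1)$-th term of $\Psi(M)$ by
\[
\td\big(z_{N_{j-1}},w^{N_j}/L_{j-1}\big)-\dim N_{j-1}.
\]
Summing over $j$, we see that \eqref{eq:admissible} is the inequality $\Psi(M')\geq\Psi(M)$.
\end{proof}

\begin{lem}\label{lem:step}
Let $E$ be admissible at level $r\leq h$, and put $d=\td(L_r/E)$.
Then there is a valuation $u:E(w^{(r)})^\times\to\ZZ^d$, trivial on $E$, such that
\begin{enumerate}
\item the linear map $B_r\to\QQ^d$ induced by $\mu\mapsto u(w^\mu)$ is surjective, and
\item if $U$ is its kernel, then $\td(z_U/L_r)=\dim U$, and the algebraic closure $E'$ of $L_r(z_U)$ is admissible at level $r+1$.
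\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_r$ be the locus of $w^{(r)}$ over $E$, which has dimension $d$.
For $r<j\leq h+1$, let $Y_j$ be the locus of $(z^{(j-1)},w^{(j)})$ over $L_{j-1}$.
We extend scalars to $L$ and form the product
\[
Z=Y_r\times Y_{r+1}\times\cdots\times Y_{h+1}\subseteq G^{n'},\qquad n'=n-\dim M_{r-1}.
\]
It is irreducible of dimension $\td(L/E)=n'$.
We denote its coordinates by $\tilde z,\tilde w$.

\begin{claim}
The variety $Z$ is rotund.
\end{claim}

\begin{proof}
Let $N\subseteq B_r\oplus\cdots\oplus B_h$ be a subspace, and let $N_j$ be the projection of $N\cap M_j$ to $B_j$.
Then $\sum_j\dim N_j=\dim N$.
Let $R_j$ be the function field over $L$ of $Y_r\times\cdots\times Y_j$, with $R_{r-1}=L$, and put
\[
P_j=L\big(\tilde z_{N\cap M_{j-1}},\tilde w^{N\cap M_j}\big)\subseteq R_j.
\]
These fields increase from $P_{r-1}=L$ to $P_{h+1}=L(\tilde z_N,\tilde w^N)$.
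Over $R_{j-1}$, the generators of $P_j$ are interalgebraic with $\tilde z_{N_{j-1}},\tilde w^{N_j}$, which are functions on the factor $Y_j$ alone.
Hence
\[
\td(P_j/P_{j-1})\geq\td(P_j/R_{j-1})=\td\big(\tilde z_{N_{j-1}},\tilde w^{N_j}/L\big).
\]
Extension of scalars preserves dimensions, so the last quantity is the term with index $j$ on the left of \eqref{eq:admissible}.
Summing over $j$ gives $\td(P_{h+1}/L)\geq\dim N$.
\end{proof}

Apply Proposition~\ref{prop:torus} to the fields $E\subseteq L$, with $Y=Y_r$ and $X=Y_{r+1}\times\cdots\times Y_{h+1}$.
This gives $u$ satisfying (1), and a torus $T$ on which $\tilde w^U$ is trivial and for which $T\times X$ is rotund.
Rotundity for the subspace $U\oplus N_{r+1}\oplus\cdots\oplus N_h$, where $N_j\subseteq B_j$ are arbitrary, says that
\[
\td\big(z_U,w^{N_{r+1}}/L_r\big)+\sum_{j=r+2}^{h+1}\td\big(z_{N_{j-1}},w^{N_j}/L_{j-1}\big)\geq\dim U+\sum_{j=r+1}^h\dim N_j.
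\]
Taking all $N_j=0$ gives $\td(z_U/L_r)=\dim U$.
Subtracting this equality from the general case gives \eqref{eq:admissible} for $E'$ at level $r+1$.
Finally, $L_r\subseteq E'\subseteq L_{r+1}$ and $\td(E'/K)=\dim M_{r-1}+d+\dim U=\dim M_r$.
\end{proof}

\subsection{Construction of the embedding}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
For $r=1,\ldots,h+1$ we construct a field $E$ which is admissible at level $r$, an integer $m$, and a $K$-embedding $\iota:E\to F_m$ such that
\begin{enumerate}
\item $s_1,\ldots,s_m\in\iota(E)$,
\item the linear map $M_{r-1}\to\QQ^m$ induced by $\mu\mapsto\ord\iota(w^\mu)$ is surjective, and
\item every $\mu\in\ZZ^n$ in the kernel of this map satisfies $z_\mu\in E$ and $\iota(z_\mu)=\Log\iota(w^\mu)$.
\end{enumerate}
At level $h+1$ we have $E=L$, and (3) is the theorem.
At level $1$ we take $E=K$ and $m=0$, using Lemma~\ref{lem:start}.
Suppose that the data are given at level $r\leq h$, and let $d,u,U,E'$ be as in Lemma~\ref{lem:step}.

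We first extend $\iota$ to $L_r$.
Extend $u$ to a valuation on $L_r$.
Its value group is $\QQ^d$, so we can choose $x_1,\ldots,x_d\in L_r$ whose values are the standard basis vectors.
They form a transcendence basis of $L_r$ over $E$, and we put $\iota(x_i)=s_{m+i}\in F_{m+d}$.
Let $\ord'$ be the valuation on $F_{m+d}$ given by the last $d$ coordinates of $\ord$.
Then $\ord'\circ\,\iota=u$ on $E(x)$, since both are trivial on $E$ and give the same pairwise distinct values to the monomials in $x$.
The field $F_{m+d}$ is algebraically closed, and all extensions of a valuation on $E(x)$ to its algebraic closure $L_r$ are conjugate.
Hence $\iota$ extends to an embedding $L_r\to F_{m+d}$ with $\ord'\circ\,\iota=u$.

Let $\lambda:M_r\to\QQ^{m+d}$ be the linear map induced by $\mu\mapsto\ord\iota(w^\mu)$.
It maps $M_{r-1}$ onto $\QQ^m$, and the induced map $B_r\to\QQ^d$ on the quotients is surjective with kernel $U$.
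So $\lambda$ is surjective, and projection to $B_r$ gives an exact sequence
\[
0\to M_{r-1}\cap\ker\lambda\to\ker\lambda\to U\to0.
\]
Choose vectors $\mu_1,\ldots,\mu_e\in\ZZ^n\cap\ker\lambda$ which lift a basis of $U$, and put $g_i=\Log\iota(w^{\mu_i})$.

\begin{claim}
The elements $g_1,\ldots,g_e$ are algebraically independent over $\iota(L_r)$.
\end{claim}

\begin{proof}
Complete the $\mu_i$ to a basis of $\ker\lambda$ by integer vectors from $M_{r-1}$.
As $\mu$ runs over this basis, the elements $\iota(w^\mu)$ have order zero.
They are multiplicatively independent modulo $K^\times$ because $V$ is multiplicatively free.
By (1) and (3), the field $\iota(L_r)(g_1,\ldots,g_e)$ contains these elements, their logarithms, and $s_1,\ldots,s_{m+d}$.
By Lemma~\ref{lem:axseries}, its transcendence degree over $K$ is at least
\[
m+d+\dim\ker\lambda=\dim M_r.
\]
On the other hand, $\td(L_r/K)=\dim M_{r-1}+d=\dim M_r-e$.
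\end{proof}

Since $z_{M_{r-1}}\subseteq L_r$, Lemma~\ref{lem:step} shows that $z_{\mu_1},\ldots,z_{\mu_e}$ is a transcendence basis of $E'$ over $L_r$.
By the claim, $\iota$ extends to an embedding $E'\to F_{m+d}$ with $\iota(z_{\mu_i})=g_i$.
Conditions (1) and (2) hold at level $r+1$.
Condition (3) holds on a basis of $\ker\lambda$, and hence on all its integer vectors by additivity.
\end{proof}

\section{Exponential-Algebraic Closedness}\label{sec:closedness}

We now turn the formal solutions into points of $V\cap\Gamma^n$.

\subsection{Bounded perturbations of the logarithm}

\begin{lem}\label{lem:bounded}
Let $g_1,\ldots,g_m\in K[[x_1,\ldots,x_m]]$ have bounded coefficients.
Then the system $\log(1+x_i)=g_i(x)$, $i=1,\ldots,m$, has a solution in $\cM^m$.
\end{lem}

\begin{proof}
Let $e\geq1$, put $N=p^e$, and choose $b\in K$ with
\[
\frac{1}{p^e(p-1)}<v(b)<\frac{1}{p^{e-1}(p-1)}.
\]
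The sequence $p^iv(b)-i$ decreases strictly up to $i=e$ and increases strictly afterwards.
Hence $v(b^j/j)$ attains its minimum over $j\geq1$ only at $j=N$, and this minimum is less than $2-e$.
Put $\kappa=(-1)^{N-1}b^N/N$ and
\[
\Phi_i(y)=\kappa^{-1}\big(\log(1+by_i)-g_i(by)\big).
\]
These are elements of the Tate algebra $K\langle y_1,\ldots,y_m\rangle$.
Since the coefficients of the $g_i$ are bounded, for large $e$ we have $\|\Phi_i-y_i^N\|<1$ in the Gauss norm.

Let $a$ run over $\{0,\ldots,N-1\}^m$, and consider the two linear maps $K\langle X_1,\ldots,X_m\rangle^{N^m}\to K\langle y\rangle$ given by
\[
(f_a)_a\mapsto\sum_ay^af_a(y_1^N,\ldots,y_m^N),\qquad (f_a)_a\mapsto\sum_ay^af_a(\Phi_1,\ldots,\Phi_m).
\]
The first is an isometric isomorphism, and their difference has operator norm less than $1$.
So the second is an isomorphism too, and $K\langle y\rangle/(\Phi_1,\ldots,\Phi_m)$ has dimension $N^m>0$.
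Every maximal ideal of $K\langle y\rangle$ is the ideal of a point of $\cO^m$.
Hence the $\Phi_i$ have a common zero $y\in\cO^m$, and $x=by$ is a solution.
\end{proof}

\subsection{Specializing formal solutions}

Both parts of Theorem~\ref{thm:eac} are contained in the following statement.

\begin{thm}\label{thm:main}
Let $V\subseteq G^n$ be a rotund and multiplicatively free variety over $K$, and let $\Lambda\subset K[V]$ be a finite-dimensional $\QQ_p$-subspace.
Then there is a point of $V\cap\Gamma^n$ at which no non-zero element of $\Lambda$ vanishes.
\end{thm}

\begin{proof}
We first reduce to the case $\dim V=n$.
Let $\dim V=n+e$.
By Lemma~\ref{lem:forms} there are $g_1,\ldots,g_e\in K[V]$ such that the $\eta_j$ and the $dg_i$ form a basis of $\Omega_{K(V)/K}$.
For each $i$, the functions $g_i-c$ with $c\in K$ are multiplicatively independent modulo $K^\times$.
So we can choose $c_1,\ldots,c_e\in K$ successively such that $w_1,\ldots,w_n,g_1-c_1,\ldots,g_e-c_e$ are multiplicatively independent modulo $K^\times$.
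Adding the coordinates $z_{n+i}=g_i$ and $w_{n+i}=g_i-c_i$ identifies a dense open subset of $V$ with a multiplicatively free subvariety $V'\subseteq G^{n+e}$.
Each $\eta_{n+i}$ is a non-zero multiple of $dg_i$, so $V'$ is rotund.
It suffices to prove the theorem for $V'$.

So assume that $\dim V=n$, and identify $K(V)$ with a subfield of $F_m$ using Theorem~\ref{thm:formal}.
By splitting the filtration of $\Lambda$ given by $\ord$, write $\Lambda=\Lambda_1\oplus\cdots\oplus\Lambda_l$, where the non-zero elements of $\Lambda_i$ all have the same order and these $l$ orders are distinct.
Apply Lemma~\ref{lem:series} to the non-zero coordinates and to bases of the $\Lambda_i$.
We get a system of parameters $t$ such that
\[
z_j\in K\{t\}[t^{-1}],\qquad w_j=t^{a_j}f_j,\qquad \Lambda_i=t^{b_i}\Lambda_i',
\]
where $a_j,b_i\in\ZZ^m$, the $b_i$ are distinct, and the $f_j$ and all non-zero elements of the $\Lambda_i'$ are units of $K\{t\}$.

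By Theorem~\ref{thm:formal}, the $\QQ$-linear map $\mu\mapsto\sum_j\mu_j(z_j-\Log f_j)$ vanishes whenever $\sum_j\mu_ja_j=0$.
Hence there are $\ell_1,\ldots,\ell_m\in K\{t\}[t^{-1}]$ with
\begin{equation}\label{eq:param}
z_j=\Log f_j+\sum_{i=1}^ma_{ji}\ell_i,\qquad j=1,\ldots,n.
\end{equation}
Let $D=\{\tau\in K^m:0<|\tau_i|\leq\varepsilon\text{ for all }i\}$.
We take $\varepsilon$ so small that all the series above, and also the $f_j^{-1}$, converge on $D$, and that $(\Log f_j)(\tau)=\log(f_j(\tau))$ on $D$.
Evaluation at $\tau\in D$ is then a $K$-algebra homomorphism $K[V]\to K$, that is, a point $P(\tau)\in V(K)$.

\begin{claim}\label{claim:solve}
For every $c\in D$ there is $\tau\in D$ with $v(\tau_i)=v(c_i)$ for all $i$ and $P(\tau)\in\Gamma^n$.
\end{claim}

\begin{proof}
We have $\log(w_j(\tau))=(\Log f_j)(\tau)+\sum_ia_{ji}\log\tau_i$.
By \eqref{eq:param}, it is enough to solve $\log\tau_i=\ell_i(\tau)$ for all $i$.
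With $\tau_i=c_i(1+x_i)$ this system becomes
\[
\log(1+x_i)=\ell_i\big(c_1(1+x_1),\ldots,c_m(1+x_m)\big)-\log c_i.
\]
Every Laurent monomial in the $1+x_i$ lies in $\ZZ[[x]]$, and $\ell_i$ converges at $c$.
So the right-hand sides are power series in $x$ with bounded coefficients, and Lemma~\ref{lem:bounded} applies.
\end{proof}

It remains to choose $c$.
Give each $\Lambda'_i$ the maximum norm with respect to a $\QQ_p$-basis.
Its unit sphere is compact, and $f\mapsto f(0)$ is continuous and has no zero there.
So $v(f(0))$ takes finitely many values on the unit sphere.
This has two consequences.
First, there is an integer $N\geq1$ such that $v(f(0))\in\frac1N\ZZ$ for all $i$ and all non-zero $f\in\Lambda_i'$.
Second, after decreasing $\varepsilon$, we have $v(f(\tau))=v(f(0))$ for all these $f$ and all $\tau\in D$.

Choose $c\in D$ such that the vector $v(c)\in\QQ^m$ satisfies
\[
(b_i-b_j)\cdot v(c)\notin\tfrac1N\ZZ\qquad\text{for all }i\neq j.
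\]
This is possible because the excluded vectors lie on a locally finite family of hyperplanes.
Let $\tau$ be given by Claim~\ref{claim:solve}.
If $g=g_1+\cdots+g_l\neq0$ with $g_i\in\Lambda_i$, then each non-zero $g_i$ satisfies $v(g_i(\tau))\in b_i\cdot v(c)+\frac1N\ZZ$.
These valuations are finite and pairwise distinct, so $g$ does not vanish at $P(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eac}]
Let $g\in K[V]$ be non-zero and let $A\subset K$ be finite.
Apply Theorem~\ref{thm:main} to the $\QQ_p$-span of $g,z_1,\ldots,z_n$ and $A$.
We obtain a point $P\in V\cap\Gamma^n$ with $g(P)\neq0$, which proves (1).
Suppose that $V$ is free.
If $\mu\in\QQ^n$ is non-zero and $a$ lies in the $\QQ$-span of $A$, then $z_\mu-a$ is a non-zero element of our space, so it does not vanish at $P$.
This proves (2).
\end{proof}

\section{The Model Theory of the Logarithm}\label{sec:model}

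\subsection{\texorpdfstring{$\Gamma$}{Gamma}-fields}

We use the framework of \cite{BK18}, in the case summarized in \cite[\S\S3--4]{Kir19}.

\begin{defn}
A \emph{$\Gamma$-field} is a field $F$ with a divisible subgroup $\Gamma(F)\subseteq G(F)$.
It is \emph{full} if $F$ is algebraically closed and $\Gamma(F)$ projects onto both factors of $G(F)$.
A full $\Gamma$-field is \emph{$\Gamma$-closed} if $\Gamma(F)^n$ meets every free and rotund $V\subseteq G^n$ of dimension $n$ over $F$ in a Zariski dense set.

For a $\Gamma$-subfield $C$ of $F$ and a finite tuple $b$ from $\Gamma(F)$, put
\[
\delta(b/C)=\td(b/C)-\ldim_\QQ(b/\Gamma(C)).
\]
We call $C$ \emph{relatively closed} in $F$ if $\delta(b/C)>0$ whenever $b$ is not contained in $\Gamma(C)$.
We say that $F$ has the \emph{countable closure property} if every finite subset lies in a countable relatively closed subfield.
\end{defn}

The pair $(K,\Gamma)$ is a full $\Gamma$-field, and it is $\Gamma$-closed by Theorem~\ref{thm:eac}.
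For a finite set $A\subset K$, let $C_A$ be the common kernel of all derivations $\partial$ of $K$ which vanish on $A$ and satisfy $\partial\log w=\partial w/w$ for all $w\in K^\times$.
This is an algebraically closed field containing $A$, and $w\in C_A$ if and only if $\log w\in C_A$.

The countability in the next lemma also follows from the derivations constructed in \cite{EV26} using Hensel minimality.
We give a direct argument along the lines of \cite[Lemma 5.12]{Zil05}.

\begin{lem}\label{lem:ccp}
The field $C_A$ is countable and relatively closed in $K$.
\end{lem}

\begin{proof}
It is relatively closed by Theorem~\ref{thm:ax}.
Let $k$ be the algebraic closure of $\QQ(A)$, and let $c\in C_A$.
By the duality between derivations and differentials, $dc\in\Omega_{K/k}$ is a $K$-linear combination of finitely many forms $\eta_j=dz_j-dw_j/w_j$ with $(z_j,w_j)\in\Gamma$.
We may take these forms to be linearly independent.
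The locus of $(c,z,w)$ over $k$ then has a smooth dense open subset $X$, defined over $k$, at each point of which the $\eta_j$ are independent and the differential of the first coordinate lies in their span.

By the implicit function theorem, the equations $z_j=\log w_j$ cut out a $p$-adic analytic submanifold of $X(K)$.
It contains our point $(c,z,w)$, and the first coordinate is locally constant on it.
As $K$ is a separable metric space, this coordinate takes only countably many values there.
There are countably many choices for $X$, so $C_A$ is countable.
\end{proof}

\subsection{Quasiminimality}

\begin{defn}
A structure is \emph{quasiminimal} if every subset which is invariant under the automorphisms fixing some countable set pointwise is countable or has countable complement.
\end{defn}

\begin{thm}[Bays--Kirby {\cite[\S11]{BK18}}]\label{thm:bk}
Every full $\Gamma$-closed $\Gamma$-field with the countable closure property is quasiminimal.
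Two such $\Gamma$-fields of the same uncountable cardinality are isomorphic if they have a common countable $\Gamma$-subfield which is relatively closed in both.
\end{thm}

The first statement is \cite[Corollary 11.7]{BK18}.
It is proved there by placing the $\Gamma$-field in an uncountably categorical class which depends only on the chosen closed subfield, and this is the second statement.

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
Quasiminimality follows from Theorem~\ref{thm:eac}, Lemma~\ref{lem:ccp} and Theorem~\ref{thm:bk}.

Let $k$ be a finite extension of $\QQ_p(\varpi)$.
The group $H=\mathrm{Gal}(\Qpbar/k)$ acts continuously on $K$ and commutes with $\log$.
We observe that every countable $H$-stable subset of $K$ lies in $\Qpbar$.
Indeed, the stabilizer of one of its elements is closed and has countable index, so it is open by Baire's theorem.
The fixed field of an open subgroup is a finite extension of $k$, by the Ax--Sen--Tate theorem \cite{Ax70}.

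For finite $A\subset k$, this observation gives $C_A\subset\Qpbar$.
Letting $k$ and $A$ vary, we see that $\Qpbar$ is a full $\Gamma$-field with the countable closure property, and that $C_\emptyset$ is relatively closed in it.

Now let $V\subseteq G^n$ be free and rotund of dimension $n$, and defined over $k$.
Let $S$ be the set of points of $V\cap\Gamma^n$ at which $V$ is smooth and $\eta_1\wedge\cdots\wedge\eta_n$ does not vanish.
By Lemma~\ref{lem:forms} and Theorem~\ref{thm:eac}, $S$ is Zariski dense in $V$.
By the inverse function theorem it is discrete, and hence countable.
It is also $H$-stable, so its points have coordinates in $\Qpbar$.
Thus $\Qpbar$ is $\Gamma$-closed.
Both $\Qpbar$ and $K$ have cardinality $2^{\aleph_0}$, so they are isomorphic by Theorem~\ref{thm:bk}.
\end{proof}

\subsection{Applications to \texorpdfstring{$p$}{p}-adic Schanuel}\label{sec:schanuel}

We use the conjecture in the form considered in \cite{EV26}.

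\begin{conj}[$p$-adic Schanuel]\label{conj:schanuel}
Every $\QQ$-linearly independent tuple $z\in\DD_p^n$ satisfies $\td(z,\exp(z)/\QQ)\geq n$.
\end{conj}

Let $F_\varpi=\QQ(\varpi^\QQ)$, with $\Gamma(F_\varpi)=\{0\}\times\varpi^\QQ$.
This group has finite rank, so $F_\varpi$ is a finitely generated $\Gamma$-field in the sense of \cite{BK18}.

\begin{thm}[Bays--Kirby {\cite[Theorems 1.7 and 8.2]{BK18}}]\label{thm:axioms}
Up to isomorphism, there is exactly one $\Gamma$-field $F$ of cardinality $2^{\aleph_0}$ extending $F_\varpi$ such that
\begin{enumerate}
\item $F$ is full,
\item every $(z,w)\in\Gamma(F)$ with $z=0$ or $w=1$ lies in $\Gamma(F_\varpi)$,
\item $\delta(b/F_\varpi)\geq0$ for every finite tuple $b$ from $\Gamma(F)$,
\item for every free and rotund $V\subseteq G^n$ of dimension $n$ over $F$, and every finite tuple $a$ from $\Gamma(F)$, some $b\in V\cap\Gamma(F)^n$ is $\QQ$-linearly independent over $\Gamma(F_\varpi)\cup a$, and
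\item $F$ has the countable closure property.
\end{enumerate}
\end{thm}

We denote this $\Gamma$-field by $\BB_\varpi$.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The field $K$ has cardinality $2^{\aleph_0}$ and satisfies (1) and (2).
The projection to $\GG_a$ identifies $\Gamma/\Gamma(F_\varpi)$ with $K$, so (4) follows from Theorem~\ref{thm:eac}(2).
Lemma~\ref{lem:ccp} gives (5).
Hence $K\cong\BB_\varpi$ if and only if $K$ satisfies (3).

Let $b=(z,w)\in\Gamma^n$, and choose a power $N$ of $p$ with $Nz\in\DD_p^n$.
Then $w_j^N/\exp(Nz_j)$ lies in the kernel of $\log$, and so is algebraic.
Therefore
\[
\delta(b/F_\varpi)=\td\big(Nz,\exp(Nz)/\QQ\big)-\ldim_\QQ(Nz).
\]
Since $(z,\exp(z))\in\Gamma^n$ for every $z\in\DD_p^n$, it follows that (3) is equivalent to Conjecture~\ref{conj:schanuel}.
\end{proof}

\begin{remark}
The field $\BB_\varpi$ depends on $\varpi$ but not on $p$.
For example, if Conjecture~\ref{conj:schanuel} holds for $p=2$ and $p=3$, then there is a field isomorphism $\CC_2\to\CC_3$ which commutes with the logarithms normalized by $\log6=0$.
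\end{remark}

\begin{thebibliography}{AKM23}

\bibitem[AKM23]{AKM23}
V.~Aslanyan, J.~Kirby and V.~Mantova, \emph{A geometric approach to some systems of exponential equations}, Int. Math. Res. Not. (2023). arXiv:2105.12679.

\bibitem[Asl24]{Asl24}
V.~Aslanyan, \emph{The existential closedness and Zilber--Pink conjectures}, Model Theory \textbf{3} (2024), no.~2. arXiv:2403.09304.

\bibitem[Ax70]{Ax70}
J.~Ax, \emph{Zeros of polynomials over local fields: the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Ax71]{Ax71}
J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[Bay26]{Bay26}
M.~Bays, \emph{SEAC from EAC modulo Schanuel: reduction to algebraic exponentials}, arXiv:2610.27963.

\bibitem[BD25]{BD25}
F.~Brown and C.~Dupont, \emph{Positive geometries and canonical forms via mixed Hodge theory}, arXiv:2501.03202.

\bibitem[BK18]{BK18}
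M.~Bays and J.~Kirby, \emph{Pseudo-exponential maps, variants, and quasiminimality}, Algebra Number Theory \textbf{12} (2018), 493--549.

\bibitem[BM17]{BM17}
W.~D.~Brownawell and D.~Masser, \emph{Zero estimates with moving targets}, J. Lond. Math. Soc. (2) \textbf{95} (2017), 441--454.

\bibitem[EV26]{EV26}
S.~Eterovi\'c and F.~Vermeulen, \emph{Hensel minimality, $p$-adic exponentiation and Tate uniformization}, arXiv:2602.16433.

\bibitem[Fra81]{Fra81}
A.~Frank, \emph{A weighted matroid intersection algorithm}, J. Algorithms \textbf{2} (1981), 328--336.

\bibitem[Gal23]{Gal23}
F.~Gallinaro, \emph{Exponential sums equations and tropical geometry}, Selecta Math. (N.S.) \textbf{29} (2023). arXiv:2203.13767.

\bibitem[GK24]{GK24}
F.~Gallinaro and J.~Kirby, \emph{Quasiminimality of complex powers}, Forum Math. Sigma \textbf{12} (2024). arXiv:2304.06450.

\bibitem[Kir09]{Kir09}
J.~Kirby, \emph{The theory of the exponential differential equations of semiabelian varieties}, Selecta Math. (N.S.) \textbf{15} (2009), 445--486.

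\bibitem[Kir19]{Kir19}
J.~Kirby, \emph{Blurred complex exponentiation}, Selecta Math. (N.S.) \textbf{25} (2019). arXiv:1705.04574.

\bibitem[KZ14]{KZ14}
J.~Kirby and B.~Zilber, \emph{Exponentially closed fields and the conjecture on intersections with tori}, Ann. Pure Appl. Logic \textbf{165} (2014), 1680--1706.

\bibitem[Man16]{Man16}
V.~Mantova, \emph{Polynomial-exponential equations and Zilber's conjecture}, with an appendix by V.~Mantova and U.~Zannier, Bull. Lond. Math. Soc. \textbf{48} (2016), 309--320.

\bibitem[Mar18]{Mar18}
N.~Mariaule, \emph{Model theory of the field of $p$-adic numbers expanded by a multiplicative subgroup}, arXiv:1803.10564.

\bibitem[MM24]{MM24}
V.~Mantova and D.~Masser, \emph{Polynomial-exponential equations: some new cases of solvability}, Proc. Lond. Math. Soc. (3) \textbf{129} (2024).

\bibitem[Mur95]{Mur95}
K.~Murota, \emph{Computing the degree of determinants via combinatorial relaxation}, SIAM J. Comput. \textbf{24} (1995), 765--796.

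\bibitem[Rob00]{Rob00}
A.~M.~Robert, \emph{A course in $p$-adic analysis}, Graduate Texts in Mathematics 198, Springer, 2000.

\bibitem[Zil05]{Zil05}
B.~Zilber, \emph{Pseudo-exponentiation on algebraically closed fields of characteristic zero}, Ann. Pure Appl. Logic \textbf{132} (2005), 67--95.

\end{thebibliography}

\end{document}
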